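# Collision and evaporation laws for interacting self-stabilizing swarms

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the zero-noise limit of several self-stabilizing (McKean–Vlasov) populations which attract their own members and one another through a finite-range potential, in any dimension. Distant swarms communicate only through rare excursions of their members. We prove that these excursions drive a closed system of equations for the masses and centres of the swarms. The lightest swarm survives for a time given by an Eyring–Kramers formula and then evaporates abruptly. The others share its mass and are displaced, and the process repeats. This establishes the dynamical metastability and coarsening predicted for the aggregation–diffusion equation. At shorter distances, near collisions between individuals can drag two swarms into contact, at a time governed by the Freidlin–Wentzell collision-cost. For the particle system we find the critical population size at which Brownian collisions of swarms take over from evaporation, and the limit law at that size.

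## 1. Introduction

We consider $n$ self-stabilizing populations with cross-interactions on the torus $\mathbb T=(\mathbb R/L\mathbb Z)^d$, $d\ge1$:
$$X^i_t=x_i-\int_0^t\nabla W\star\mu_s(X^i_s)\,ds+\sigma B^i_t,\qquad \mu_t=\sum_{i=1}^n m_i\,\mathrm{Law}(X^i_t).\tag{1.1}$$
The $B^i$ are independent Brownian motions, the masses $m_i>0$ add up to one, and $W$ is an attractive potential of range one. The measure $\mu_t$ solves the aggregation–diffusion equation
$$\partial_t\mu=\tfrac{\sigma^2}2\Delta\mu+\operatorname{div}(\mu\,\nabla W\star\mu).$$
We treat at the same time the particle system
$$Y^k_t=Y^k_0-\int_0^t\nabla W\star\mu_s(Y^k_s)\,ds+\sigma B^k_t,\qquad \mu_t=\frac1N\sum_{k=1}^N\delta_{Y^k_t},\tag{1.2}$$
in which $Nm_i+O(1)$ particles start from $x_i$. We refer to (1.1) as the case $N=\infty$.

**From individuals to swarms, and an overview of the paper.** Jabir and Tugaut [12] computed the exponential cost of the first near collision between two independent self-stabilizing diffusions. Their motivation was the effect of rare noise-induced encounters on swarms, and they left cross-interactions and multi-well landscapes open. Cross-interactions change the nature of the problem. By the time a typical individual has made a rare excursion, so has a positive fraction of its swarm, and the landscape itself has changed.

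We identify three mechanisms by which noise ends the coexistence of swarms. Let $m_1$ be the smallest mass.

* *Evaporation.* Among distant swarms, the lightest dissolves at a time of order $\sigma^de^{2m_1/\sigma^2}$ (Theorems 1.2 and 1.3).
* *Encounters.* Each near collision of two individuals gives their swarms a small impulse. These impulses can bring the swarms into contact before either loses mass (Theorem 1.4).
* *Diffusion.* For finite $N$ the centres perform slow Brownian motions, which compete with evaporation when $N\asymp\sigma^{d+2}e^{2m_1/\sigma^2}$ (Theorem 1.5).

**Notation.** We put $\beta=2/\sigma^2$, write $\rho(f)=\int f\,d\rho$, and identify radial functions with their profiles. The open ball of centre $z$ and radius $a$ is $\mathbb B(z;a)$, and $\mathcal W_1$ is the Wasserstein distance. Given centres $z=(z_1,\dots,z_n)$, we set
$$\mathbb B_i=\mathbb B(z_i;1),\qquad y_i=x-z_i,\qquad r(x)=\min_i\operatorname{dist}(x,z_i),\qquad \Omega(z)=\{r>1\}.$$
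The derivative $\partial_\nu$ points out of the balls. We fix a smooth non-decreasing $\zeta$ equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. Constants $c,C>0$ may depend on $W,L,n,d$ and on fixed cut-offs, but never on $\sigma$ or $N$.

### 1.1 Model assumptions

**(A)-(i)** *$W$ is smooth and radial, $W(0)=-1$, and $\omega:=W''(0)>0$.*

**(A)-(ii)** *$W'>0$ on $(0,1)$ and $W=0$ on $[1,\infty)$.*

**(A)-(iii)** *$L\ge8$ and $\beta^5\le N\le\infty$.*

**Remarks.** The depth and range of $W$ are normalizations. In contrast with [12], there is no external force: the wells are created by the swarms, and they can move and disappear. The finite range rules out any convexity or synchronization condition. We write $\overline W=1+W$.

### 1.2 Well-posedness, masses and centres

Both systems are strongly well posed, because $\nabla W$ is bounded and Lipschitz. We work with the rescaled measure
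$$\rho_t=\beta\,\mu_{\beta t}.$$
In this time unit the noise intensity is $\sqrt2$, the drift is $-\nabla W\star\rho_t$, and the total mass is $\beta$. Times are rescaled unless they index $\mu$ or are said to be original.

Fix a smooth radial $\chi:\mathbb R^d\to[0,1]$, equal to $1$ on $\mathbb B(0;1+g)$ and to $0$ outside $\mathbb B(0;1+2g)$. We take $g=1/4$ except in Theorem 1.4. With $\chi_i=\chi(y_i)$, the masses and centres are defined by
$$\dot M_i=Q_i:=\rho(\chi_i)-M_i,\qquad M_i\dot z_i=P_i:=\rho(\chi_iy_i).\tag{1.3}$$
For (1.1) and (1.2) we start from $M_i=\beta m_i$ and $z_i=x_i$. We will also allow arbitrary initial states, with $0<M_i(0)\le\beta$. The distance to a family of swarms in thermal equilibrium is measured by
$$V=\rho(r^4),\qquad \Sigma_i=\rho(\chi_i\,y_i\otimes y_i)-I/\omega,$$
$$\mathcal D'=V+\sum_i(|Q_i|+|P_i|),\qquad \mathcal D=\mathcal D'+\sum_i|\Sigma_i|.$$

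Our test functions have the form $f(x;M(t),z(t))$. Set $\mathcal L=\partial_t+\Delta-(\nabla W\star\rho_t)\cdot\nabla$. Itô's formula gives
$$d\rho(f)=\rho(\mathcal Lf)\,dt+d\mathcal M[\nabla f].\tag{1.4}$$
Here $\mathcal M[\xi]=0$ if $N=\infty$. Otherwise $\mathcal M[\xi]=\sqrt2\,(\beta/N)\sum_k\int\xi(Y^k)\cdot dB^k$, written in rescaled time, with bracket $(2\beta/N)\int\rho(|\xi|^2)\,dt$.

If $f$ is locally a minimum of finitely many smooth functions, the Itô–Tanaka formula gives (1.4) with "$\le$". In that case $\mathcal Lf$ is computed on a minimizing branch.

A statement holds *with high probability* (w.h.p.) if it always holds for $N=\infty$, and fails with probability $O(e^{-\beta})$ for finite $N$.

**Lemma 1.1.** *Let $\xi$ be an adapted vector field with $|\xi|\le C$. W.h.p., for all $s\le t\le e^{2\beta}$,*
$$|\mathcal M_t[\xi]-\mathcal M_s[\xi]|\le\beta^{-1/2}(1+t-s),\qquad |\mathcal M_t[\xi]|\le\frac1\beta\Big(1+\int_0^t\rho(|\xi|^2)\Big).$$

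*Proof.* The bracket grows at rate at most $C\beta^{-3}$. The oscillation over a unit interval therefore exceeds $\beta^{-1/2}/2$ with probability at most $Ce^{-c\beta^2}$. A union bound gives the first estimate. For the second, use
$$\mathbb P\big(\exists t:|\mathcal M_t|>a+\tfrac\theta2\langle\mathcal M\rangle_t\big)\le2e^{-a\theta}$$
with $a=1/\beta$ and $\theta=\beta^3$. ∎

### 1.3 Exit-time estimates and dynamical metastability

Kramers-type laws for self-stabilizing diffusions go back to Herrmann, Imkeller and Peithmann [11]; see also [14, 2]. In these works, as in [12], each law stays near one fixed Dirac mass until the event of interest. Monmarché [13] studies the exit of the particle system from a stable equilibrium as $N\to\infty$ at fixed noise. Adams, Engel and Gvalani [1] prove a separation of time scales for a single droplet with a fixed number of particles.

States with several clusters have been studied numerically and by formal asymptotics; see the survey [5]. Garnier, Papanicolaou and Yang [9] described clusters of particles as coalescing Brownian motions. Evers and Kolokolnikov [7] formally derived an exponentially slow exchange of mass in an aggregation model.

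The closest work is that of Gerber, Gvalani, Hairer, Pavliotis and Schlichting [10]. For a localized attraction on the circle, they proposed a mass-exchange model with Eyring–Kramers rates, argued that it competes with coalescence for finite $N$, and tested it numerically. Their mean-field clusters are immobile. The prediction of this competition is theirs.

To our knowledge, none of these multi-cluster descriptions has been proved. We prove a mass-exchange law in every dimension, and find that the mean-field clusters move on the scale of the interaction range.

The phenomenon is akin to slow motion for the Allen–Cahn equation [4]. The limit equations resemble quasi-stationary Ostwald ripening [3]. Test functions built from one-dimensional scale functions are classical for linear equations; see for instance [6].

### 1.4 Main results

The *vapour density* of a swarm of rescaled mass $M$ is
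$$p(M)=M\Big(\frac{e\,\omega M}{2\pi}\Big)^{d/2}e^{-M}.\tag{1.5}$$
Given $(M,z)$, let $u$ be harmonic in $\Omega(z)$ and equal to $p(M_j)$ on $\partial\mathbb B_j$ for each $j$. The effective equations are
$$dM_i=\Big(\int_{\partial\mathbb B_i}\partial_\nu u\Big)dt,\qquad M_i\,dz_i=\Big(\int_{\partial\mathbb B_i}y_i\,\partial_\nu u\Big)dt+d\mathcal N_i.$$
Here $\mathcal N_i$ is the vector martingale defined by $a\cdot\mathcal N_i=\mathcal M[a\mathbf 1_{\mathbb B_i}]$ for $a\in\mathbb R^d$. The natural clock of these equations is
$$A_t=\int_0^tp_*\,ds,\qquad p_*=\max_jp(M_j).$$

**Theorem 1.2 (effective equations).** *For every $\eta\in(0,1)$ there are $\eta_0>0$ and $M_0<\infty$ with the following property. Start from any state with $\mathcal D_0\le\eta_0$. Let $\tau$ be the first time at which two centres are within distance $3$, or $\min_jM_j\le M_0$, or $t=e^{2\beta}$. W.h.p., for all $t<\tau$ and all $i$, we have $\mathcal D_t\le\eta$ and*
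$$\Big|M_i(t)-M_i(0)-\int_0^t\!\!\int_{\partial\mathbb B_i}\partial_\nu u\Big|\le\eta(1+A_t).\tag{1.6}$$
*Moreover, as long as the lift of $z_i$ to $\mathbb R^d$ stays within $1/\eta$ of $z_i(0)$,*
$$\Big|M_i(t)\big(z_i(t)-z_i(0)\big)-\int_0^t\!\!\int_{\partial\mathbb B_i}(x-z_i(0))\,\partial_\nu u-\mathcal N_i(t)\Big|\le\eta(1+A_t).\tag{1.7}$$

The masses may be equal, or of entirely different orders. This uniformity lets us follow a swarm until it disappears.

Suppose that swarm $1$ is strictly the lightest. Let $h$ be harmonic in $\Omega(z)$, equal to $1$ on $\partial\mathbb B_1$ and to $0$ on the other spheres. Its capacity is $\kappa(z)=-\int_{\partial\mathbb B_1}\partial_\nu h$. Consider the system
$$\frac{dm_i}{ds}=\int_{\partial\mathbb B_i}\partial_\nu h,\qquad m_i\frac{dz_i}{ds}=\int_{\partial\mathbb B_i}y_i\,\partial_\nu h.\tag{1.8}$$

Put $\pi^0=\sum_im_i\delta_{x_i}$. Suppose that $\pi^{k-1}$ has at least two atoms and a unique lightest one. Call its mass $a_k$ and its capacity $\kappa_k$. Run (1.8) from $\pi^{k-1}$ until this atom has lost all its mass, and call the resulting measure $\pi^k$. The construction stops when one atom is left or two atoms tie for the smallest mass.

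**Theorem 1.3 (coarsening and lifetimes).** *Let $N=\infty$. There is $D_*=D_*(n,d)$ such that, if the $x_i$ are at least $D_*$ apart, the construction above is well defined. There are times $0=T_0<T_1<\cdots$ such that, for each of its stages $k$ and each $\delta\in(0,1)$, as $\sigma\downarrow0$,*
$$\sup_{T_{k-1}\le t\le(1-\delta)T_k}\mathcal W_1(\mu_t,\pi^{k-1})\to0,\qquad \mathcal W_1(\mu_{T_k},\pi^k)\to0,$$
$$T_k=\frac{1+o(1)}{\kappa_ka_k}\Big(\frac{\pi\sigma^2}{e\,\omega a_k}\Big)^{d/2}\exp\Big[\frac{2\hat a_k}{\sigma^2}\Big].\tag{1.9}$$
*Here $\hat a_k=a_k+o(1)$ is the mass that $\mu_{T_{k-1}}$ gives to the unit ball around the lightest atom of $\pi^{k-1}$. In particular $\hat a_1=\min_im_i$.*

For two swarms with $m_1\le m_2$ at distance $D>2$, define the *collision-cost*
$$H(D)=\min\big\{m_1\overline W(a)+m_2\overline W(b):\ a,b\ge0,\ a+b=D-1\big\}.$$
This is the counterpart of the cost in [12]. It is the least action that brings one member of each swarm within interaction range. For $D\ge3$ it equals $m_1$, the exponent in (1.9). It is smaller than $m_1$ if, for instance, $\overline W((D-1)/2)<m_1$.

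**Theorem 1.4 (collision-law for two swarms).** *Let $N=\infty$, $n=2$ and $x_2-x_1=D\mathbf e$, where $|\mathbf e|=1$ and $D=\operatorname{dist}(x_1,x_2)>2$. Assume that $H(D)<m_1\le m_2$. Fix $R\in(2,D)$ and take $g=(R-2)/4$. Let $\mathcal C_R$ be the first original time at which the centres are at distance $R$. Then*
$$\frac{\sigma^2}2\log\mathcal C_R\to H(D),\qquad \mu_{\mathcal C_R}\to m_1\delta_{x_1+m_2(D-R)\mathbf e}+m_2\delta_{x_2-m_1(D-R)\mathbf e}.$$

**Theorem 1.5 (particle systems).** *Let $N<\infty$ and $n\ge2$, and let $m_1$ be strictly the smallest mass.*

*(i) The conclusions of Theorem 1.3 hold in probability for every stage $k$ with $\liminf\beta^{-1}\log N>a_k$. For $k=1$ it suffices that $Np(\beta m_1)\to\infty$.*

*(ii) Suppose that $Np(\beta m_1)\to\Lambda\in[0,\infty)$, and let $3<R<\min_{i\ne j}\operatorname{dist}(x_i,x_j)$. Let $S$ be the first rescaled time at which two centres are at distance $R$ or $M_1\le\beta m_1-\sqrt\beta$. Then, in law,*
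$$\big(S/N,\;z(S)\big)\longrightarrow\big(s_c\wedge s_e,\;Z(s_c\wedge s_e)\big).$$
*Here $Z_i=x_i+\sqrt{2/m_i}\,\mathcal B^i$ for independent Brownian motions $\mathcal B^i$. The time $s_c$ is the first at which two of the $Z_i$ are at distance $R$, and*
$$s_e=\inf\Big\{s:\Lambda\int_0^s\kappa(Z)\ge1\Big\}.$$

**Remark 1.6.** No tie occurs in Theorem 1.3 if $m_{k+1}>m_1+\dots+m_k$ for all $k$. For $d\ge3$, none occurs for any distinct masses placed far enough apart (Remark 4.2).

For two swarms on the circle at distance $D\le L/2$, one has $\kappa=(D-2)^{-1}+(L-D-2)^{-1}$. Along (1.8), the quantity $L-2D$ stays proportional to $(m_1m_2)^{2/(L-4)}$. The survivor therefore moves towards the evaporating swarm by
$$\frac{L-2D}{L-4}\int_0^{m_1}\Big(\frac{m(1-m)}{m_1m_2}\Big)^{2/(L-4)}\frac{dm}{1-m}.$$

The main difficulty is that the rates depend exponentially on the unknown law. The rescaled force has size $M_i$, yet it must be known up to $o(1)$ for exponentially long times. Section 2 obtains this precision from a few moments. Section 3 computes the exponentially small fluxes and proves Theorem 1.2. Theorems 1.3 and 1.4 are proved in Section 4, and Theorem 1.5 in Section 5.

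We do not treat the formation of swarms from a spread-out initial law. Nor do we follow the evolution after the stopping times of Theorems 1.4 and 1.5(ii).

## 2. On the stability of a family of swarms

In Sections 2 and 3, $M_0$ is large. We work up to the first time at which two centres are within distance $2+4g$, or $\min_iM_i\le M_0$, or $t=e^{2\beta}$. Until then the $\chi_i$ do not overlap, and
$$M_0\le M_i\le\beta,\qquad|\dot M_i|\le\mathcal D',\qquad|\dot z_i|\le\mathcal D'/M_i.$$

### 2.1 The effective force

Put $U_M=MW+\Delta W/(2\omega)$.

**Lemma 2.1.** *(i) Uniformly on $\mathbb T$,*
$$\nabla W\star\rho=\sum_i\nabla U_{M_i}(y_i)+O\big(\mathcal D+\sqrt{\mathcal D}\big).$$

*(ii) Let $0<\delta\le g$, and let $f\in C^1(\mathbb T)$ be affine on each $\mathbb B(z_j;1+\delta)$. Then*
$$|\rho(\nabla f\cdot\nabla W\star\rho)|\le C\|\nabla f\|_\infty\,\rho(r\ge\delta)^2.$$
*If the centres are at least $3$ apart, one factor $\rho(r\ge\delta)$ can be replaced by $\rho(r\ge1)$.*

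*Proof.* (i) By Taylor's formula, $\nabla W\star(\chi_i\rho)$ equals
$$(M_i+Q_i)\nabla W-\nabla^2W\,P_i+\tfrac12\nabla^3W:(I/\omega+\Sigma_i),$$
evaluated at $y_i$, up to $C\rho(\chi_i|y_i|^3)$. By Cauchy–Schwarz this remainder is at most $C\sqrt{(1+\mathcal D)V}$. The remaining mass $\rho(1-\sum_i\chi_i)$ is at most $V$.

(ii) Since $\nabla W$ is odd, the quantity to be estimated is
$$\tfrac12\iint(\nabla f(x)-\nabla f(x'))\cdot\nabla W(x-x')\,\rho(dx)\rho(dx').$$
The integrand vanishes unless $|x-x'|<1$ and the two points are not in a common ball $\mathbb B(z_j;1+\delta)$. Both points then satisfy $r\ge\delta$. If the centres are $3$ apart, the points cannot lie in two different unit balls either, so one of them satisfies $r\ge1$. ∎

Suppose that $\mathcal D\le K$, and let $F$ be increasing. At points outside the balls $\mathbb B_j$, $j\neq i$, part (i) gives
$$\mathcal L[F(|y_i|)]\le F''+\Big(\frac{d-1}{|y_i|}-M_iW'+b\Big)F',\qquad b=b(K).\tag{2.1}$$

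### 2.2 Relaxation of the moments

**Proposition 2.2.** *For each $K\ge1$ there is $C_K\ge K$ such that, if $\mathcal D_0\le K$ and $M_0\ge C_K$, then w.h.p.*
$$\mathcal D_t\le C_K\big(e^{-t/C_K}\mathcal D_0+M_0^{-1/2}\big).$$
*The same inequality holds with $\mathcal D'$ in place of $\mathcal D$ on both sides.*

*Proof.* We argue until $\mathcal D$ reaches a level $K'>K$, to be chosen at the end. Let $b=b(K')$ and $M_0\ge K'$, so that $|\dot z_i|\le1$. In this proof $C$ does not depend on $K'$, and $\epsilon$ denotes any quantity bounded by $C(K')M_0^{-1/2}$.

We first deal with the noise. Suppose that $a_s\ge c(K')>0$, and that $\mathcal M$ satisfies the first bound of Lemma 1.1. The solution of $dJ=-aJ\,dt+d\mathcal M$ with $J_0=0$ is
$$J_t=e^{-\int_0^ta}\mathcal M_t+\int_0^ta_se^{-\int_s^ta}(\mathcal M_t-\mathcal M_s)\,ds.$$
Hence $|J_t|\le\epsilon$. All the martingales below therefore contribute only $\epsilon$.

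**Step 1: the fourth moment.** Take a smooth $\vartheta\ge0$ equal to $0$ on $[0,1/2]$ and to $b+2d+4$ on $[3/4,\infty)$. Define
$$F(a)=\int_0^a4s^3e^{-\int_0^s\vartheta}ds,\qquad\Phi=F(r).$$
Then $r^4/C\le\Phi\le r^4$ and $|\nabla\Phi|\le C$. We apply (2.1) to a nearest centre $z_i$.

* For $r\le1/2$ we have $W'(r)\ge r/C$. Thus $\mathcal L\Phi\le C(K')r^2-M_ir^4/C\le-r^4+C(K')M_i^{-2}$.
* For $1/2\le r\le3/4$ we have $\mathcal L\Phi\le-F'$, because $M_i$ is large.
* For $r\ge3/4$ we have $\mathcal L\Phi\le-F'$, by the choice of $\vartheta$.

Since $\rho(\mathbb B_i)\le2M_i$, it follows that $\rho(\mathcal L\Phi)\le-c'\rho(\Phi)+\epsilon$ for some $c'=c'(K')\in(0,1/2]$. Consequently
$$V_t\le Ce^{-c't}V_0+\epsilon.\tag{2.2}$$

**Step 2: mass and first moment.** Apply (1.4) and Lemma 2.1(ii) to $\chi_i$ and $\chi_iy_i$. We have $\dot z_i\,\rho(\chi_i)=P_i+P_iQ_i/M_i$, so
$$dQ_i=\big(-Q_i+O(V+V^2)\big)dt+d\mathcal M,$$
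$$dP_i=\big(-P_i+O(V+V^2)+\epsilon\big)dt+d\mathcal M.$$
By (2.2), $|Q_i|+|P_i|\le CKe^{-c't}\mathcal D'_0+\epsilon$.

**Step 3: second moment.** We have $\nabla W(y)=\omega y+O(|y|^3)$ and $\rho(\chi_i|y_i|)\le C(K')\sqrt{M_i}$. Therefore
$$\rho\big(\mathcal L(\chi_i\,y_i\otimes y_i)\big)=2M_iI-2\omega M_i(I/\omega+\Sigma_i)+M_i\big(O(V)+\epsilon\big).$$
In other words,
$$d\Sigma_i=-2\omega M_i\big(\Sigma_i+O(V)+\epsilon\big)dt+d\mathcal M.$$
For $M_0$ large this yields $|\Sigma_i|\le Ce^{-c't}\mathcal D_0+\epsilon$.

Altogether $\mathcal D_t\le CK^2+\epsilon$. Choose $K'=CK^2+2$, and then $M_0$ so large that $\epsilon\le1$. The level $K'$ is never reached, and the claimed bounds follow. ∎

## 3. On the exchange of mass and momentum between swarms

### 3.1 An a priori bound on the excursions

For $0\le a\le\operatorname{diam}\mathbb T$, put
$$\hat a=a\vee M^{-1/2},\qquad w_M(a)=\hat a^{1-d}e^{MW(a)}.$$
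There is $\lambda_0\ge1$ such that, on $[\lambda_0M^{-1/2},1/2]$,
$$\Big(\frac{w_M}{Ma}\Big)'=w_M\Big(\frac{W'}a-\frac d{Ma^2}\Big)\ge c\,w_M.$$
Hence, for $\lambda\ge\lambda_0$,
$$\int_{\lambda/\sqrt M}^aw_M\le\frac{C\,w_M(a)}{Ma},\qquad \lambda M^{-1/2}\le a\le\tfrac12.\tag{3.1}$$

The function $w_M$ is comparable to $w_M(0)$ on $[0,\lambda_0M^{-1/2}]$. It then increases up to $1/2$, and is comparable to $e^{MW}$ afterwards. Since $W$ is strictly increasing on $[0,1]$, we obtain, uniformly as $M\to\infty$,
$$w_M(s)\le Cw_M(a)\quad(s\le a),\qquad\int_0^{a\wedge1}w_M=o(1)\,w_M(a).\tag{3.2}$$
In particular,
$$cM^{(d-1)/2}e^{-M}\le w_M\le C,\qquad w_M\le Ce^{-cM}\ \text{ on }[0,\tfrac12].\tag{3.3}$$

Define a bounded weight on $\mathbb T$ by
$$\mathsf w=\Big(1+\frac1{\sqrt{M_i}\,\hat r^2}\Big)w_{M_i}(r)\ \text{ on }\mathbb B_i,\qquad\mathsf w=1\ \text{ on }\{r\ge1\}.$$

**Lemma 3.1.** *Suppose that $\mathcal D\le K$ and that $M_0$ is large. There is a test function $G\ge0$ such that*
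$$G+|\nabla G|\le C\mathsf w,\qquad G\le Cr^4,\qquad\rho(\mathcal LG)\le Cp_*-c\,\rho(\mathsf w),$$
*with constants depending on $K$. Consequently, w.h.p.,*
$$\int_0^t\rho(\mathsf w)\,ds\le C(1+A_t).\tag{3.4}$$

*Proof.* With $b$ as in (2.1), set
$$\Gamma_M(a)=\int_0^a\zeta(\sqrt Ms)\,s^{1-d}\exp\Big(MW(s)-(b+1)s+\frac1{\sqrt M\,s}\Big)ds,$$
$$G=\min_i\Gamma_{M_i}(\operatorname{dist}(\cdot,z_i)).$$
We have $\Gamma_M(1)=o(1)$ and $\Gamma_M(1+4g)\ge c$. So on $\mathbb B_i$ the minimum is attained by the index $i$, and (2.1) applies to a minimizing branch at every point.

The bounds on $G$ and $\nabla G$ follow from (3.2), (3.3) and the vanishing of $\Gamma_M$ on $[0,M^{-1/2}]$.

For $a\ge2M^{-1/2}$ we have $\Gamma_M'\ge cw_M$ and
$$\Gamma_M''+\Big(\frac{d-1}a-MW'+b\Big)\Gamma_M'=-\Big(1+\frac1{\sqrt Ma^2}\Big)\Gamma_M'.$$
For $a\le2M^{-1/2}$, both the left-hand side and $\mathsf w$ are at most $CM^{d/2}e^{-M}\le Cp(M)/M$. This region carries mass at most $2M$. Finally, $|\dot M\,\partial_M\Gamma_M|=o(1)w_M$ by (3.2). This proves the bound on $\rho(\mathcal LG)$.

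Now integrate (1.4). We have $\rho_0(G)\le C$. Since $|\nabla G|^2\le C\mathsf w$, the second bound of Lemma 1.1 lets us absorb the martingale. This gives (3.4). ∎

### 3.2 Proof of Theorem 1.2

**Outline of the proof.** We extend an affine function from $\mathbb B_i$ harmonically to $\Omega(z)$. The Laplacian of this extension is carried by the spheres $\partial\mathbb B_j$. A first corrector transfers it to the core of each swarm. A second corrector replaces it there by its Gaussian mean.

Fix $i$. Let $\ell$ be either the constant $1$ or a coordinate of $x-z_i(0)$. Put $\ell_i=\ell$ and $\ell_j=0$ for $j\ne i$.

We use two parameters, $\delta\le g/2$ and $\lambda\ge\lambda_0$. Constants $C$ may depend on $\eta$, but not on $\delta$ or $\lambda$; constants $C'$ may depend on all three. The symbol $o(1)$ refers to $\eta_0\to0$ and $M_0\to\infty$ with $\delta,\lambda$ fixed. By Proposition 2.2, $\sup_t\mathcal D_t=o(1)$ w.h.p.

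**Step 1: the outer function.** Let $\phi$ be harmonic in $\Omega(z)$ with $\phi=\ell_j$ on $\partial\mathbb B_j$. By elliptic regularity, $\phi$ is smooth in $(x,z)$ up to the boundary. The bounds are uniform, because the admissible configurations form a compact set. Define
$$\phi^\delta=\ell_j+\zeta\Big(\frac{|y_j|-1}\delta\Big)(\phi-\ell_j)\quad\text{on }\mathbb B(z_j;1+2\delta),$$
and $\phi^\delta=\phi$ elsewhere.

Then $\Delta\phi^\delta=\sum_jk_j(y_j)$, where $k_j$ is supported in $\{1+\delta\le|y|\le1+2\delta\}$. The function $\phi-\ell_j$ and its angular derivatives vanish on $\partial\mathbb B_j$. Hence $k_j$ and its first two angular derivatives are bounded by $C/\delta$. By the divergence theorem and Green's identity,
$$\sum_jp(M_j)\int k_j=\sum_j\int_{\partial\mathbb B_j}u\,\partial_\nu\phi=\int_{\partial\mathbb B_i}\ell\,\partial_\nu u.\tag{3.5}$$

The derivative $\partial_t\phi^\delta$ is $o(1)$ and vanishes on the unit balls. By Lemma 2.1(ii), the interaction term is at most $C'V\rho(r\ge1)$. Therefore
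$$\rho(\mathcal L\phi^\delta)=\sum_j\rho(k_j)+o(1)\rho(\mathsf w),\qquad\rho(\phi^\delta)=M_i\,\ell(z_i)+o(1).\tag{3.6}$$

**Step 2: from the sphere to the core.** Fix $j$ and drop it from the notation. Write $y=a\theta$ with $|\theta|=1$; for $d=1$ there are no angular derivatives. The function
$$\mathcal K(a,\theta)=\int_a^\infty k(s\theta)s^{d-1}ds$$
and its first two angular derivatives are bounded by $C$. It does not depend on $a$ for $a\le1$, and it vanishes for $a\ge1+2\delta$. Put
$$f(y)=\chi(y)\int_0^a\zeta(\sqrt Ms/\lambda)\,s^{1-d}e^{U_M(s)}\mathcal K(s,\theta)\,ds.$$
The radial part of $\Delta-\nabla U_M\cdot\nabla$ is $a^{1-d}e^{U_M}\partial_a(a^{d-1}e^{-U_M}\partial_a\,\cdot)$. Since $U_M=0$ on the support of $k$, we get
$$(\Delta-\nabla U_M\cdot\nabla)f=-k+\frac{\sqrt M}\lambda\zeta'\Big(\frac{\sqrt Ma}\lambda\Big)a^{1-d}e^{U_M}\mathcal K(1,\theta)+\mathcal E.$$

The error $\mathcal E$ comes from the angular Laplacian and from $\chi$. It vanishes for $a\le\lambda M^{-1/2}$, and otherwise
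$$|\mathcal E|\le\frac C{a^2}\int_{\lambda/\sqrt M}^{a\wedge(1+2\delta)}w_M.$$
For $a\le1/2$, (3.1) bounds this by $Cw_M/(Ma^3)\le C\mathsf w/\lambda$. For $a\ge1/2$, (3.2) bounds it by $(C\delta+o(1))\mathsf w$.

The same estimates give
$$|\nabla f|+|\partial_Mf|+|\nabla_zf|\le C'\mathsf w,\qquad|f|\le C'r^4.$$
By Lemma 2.1(i), replacing $\Delta-\nabla U_M\cdot\nabla$ by $\mathcal L$ therefore costs only $o(1)\mathsf w$.

On $\{a\le2\lambda M^{-1/2}\}$ we have $U_M=-M+\omega Ma^2/2+d/2+o(1)$. Set
$$q=M^{d/2}e^{d/2-M},\qquad\psi(\xi)=\frac1\lambda\zeta'\Big(\frac{|\xi|}\lambda\Big)|\xi|^{1-d}e^{\omega|\xi|^2/2}\,\mathcal K\Big(1,\frac\xi{|\xi|}\Big).$$
Since $Mq\le Cp_*$, we have proved that
$$\big|\rho(\mathcal Lf)+\rho(k)-q\,\rho\big(\psi(\sqrt My)\big)\big|\le C(\delta+\lambda^{-1})\rho(\mathsf w)+o(1)\big(\rho(\mathsf w)+p_*\big).\tag{3.7}$$

**Step 3: averaging in the core.** Let $\gamma$ be the centred Gaussian law with covariance $I/\omega$. In polar coordinates, $\gamma(\psi)=(\omega/2\pi)^{d/2}\int k$. By (1.5),
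$$Mq\,\gamma(\psi)=p(M)\int k.$$
Let $(\mathcal P_s)$ be the semigroup generated by $\Delta-\omega\xi\cdot\nabla$, and put
$$\Psi=\int_0^\infty\big(\mathcal P_s\psi-\gamma(\psi)\big)ds.$$
Then $(\Delta-\omega\xi\cdot\nabla)\Psi=\gamma(\psi)-\psi$. The identity $\nabla\mathcal P_s=e^{-\omega s}\mathcal P_s\nabla$ gives $|\nabla\Psi|\le C'$ and $|\Psi|+|\nabla_z\Psi|\le C'(1+|\xi|)$.

Define $\tilde f=(q/M)\chi(y)\Psi(\sqrt My)$. By (3.3),
$$|\tilde f|+|\nabla\tilde f|+|\partial_t\tilde f|\le C'qM^{-1/2}\le C'\mathsf w$$
on the support of $\chi$. The drift there equals $-\omega My+O(1+M|y|^3)$. Hence, on that support,
$$\big|\mathcal L\tilde f-q\chi\,\big(\gamma(\psi)-\psi(\sqrt My)\big)\big|\le C'qM^{-1/2}(1+M|y|^3).$$
The support has $\rho$-mass at most $2M$ and third moment at most $C$. Also $\rho(\chi)=M+o(1)$. Therefore
$$\rho(\mathcal L\tilde f)=p(M)\int k-q\,\rho\big(\psi(\sqrt My)\big)+o(1)p_*,\qquad\rho(\tilde f)=o(1).\tag{3.8}$$

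**Step 4: conclusion.** Let $\Theta=\phi^\delta+\sum_j(f_j+\tilde f_j)$. Combining (3.5)–(3.8), we find $\rho(\Theta)=M_i\ell(z_i)+o(1)$ and
$$\Big|\rho(\mathcal L\Theta)-\int_{\partial\mathbb B_i}\ell\,\partial_\nu u\Big|\le C(\delta+\lambda^{-1})\rho(\mathsf w)+o(1)\big(\rho(\mathsf w)+p_*\big).$$
Moreover, $|\nabla\Theta-\mathbf 1_{\mathbb B_i}\nabla\ell|^2\le C'\mathsf w$. Lemma 1.1 and (3.4) then give, w.h.p.,
$$\mathcal M_t[\nabla\Theta]=\nabla\ell\cdot\mathcal N_i(t)+o(1)(1+A_t).$$

Integrate (1.4) and use (3.4) once more. The left-hand sides of (1.6) and (1.7) are at most
$$\big(C(\delta+\lambda^{-1})+o(1)\big)(1+A_t).$$
It remains to choose $\delta$ and $\lambda$, and then $\eta_0$ and $M_0$. ∎

## 4. On coarsening and collisions for the self-stabilizing diffusions

### 4.1 The limit system

We call the swarms $j\ne1$ *receivers*. The vector $\mathcal R(z)=\int_{\partial\mathbb B_1}y_1\,\partial_\nu h$ is the *recoil* of the evaporating swarm.

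**Lemma 4.1.** *There are $D_1,c_1>0$, depending only on $n$ and $d$, with the following property. Suppose that $4\le|z_1-z_j|\le7$, that all the other centres are at least $D_1$ from $z_j$, and that $L\ge D_1$. Then $\mathcal R(z)\cdot(z_1-z_j)\ge c_1$.*

*Proof.* Suppose not, and take counterexamples with $D_1\to\infty$ and $c_1\to0$. Along a subsequence, $h$ converges locally in $C^1$, up to the boundary. The limit is harmonic outside two balls $\mathbb B_1,\mathbb B_j$ of $\mathbb R^d$, takes values in $[0,1]$, and has the same boundary values. It satisfies $\mathcal R\cdot(z_1-z_j)\le0$.

Let $x^*$ be the reflection of $x$ in the hyperplane through $z_1$ orthogonal to $z_1-z_j$. Consider $h(x^*)-h(x)$ on the side of $z_j$. This function is bounded and harmonic outside the balls. It vanishes on the hyperplane and on $\partial\mathbb B_1$, and it is positive on $\partial\mathbb B_j$.

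Brownian motion leaves a half-space almost surely, so the maximum principle applies. Hopf's lemma gives $\partial_\nu h(x^*)>\partial_\nu h(x)$ on the open half of $\partial\mathbb B_1$ facing $z_j$. Hence $\mathcal R\cdot(z_1-z_j)>0$, a contradiction. ∎

We can now check that the measures $\pi^k$ are well defined. On the sphere of a receiver we have $\partial_\nu h\ge0$, so $m_j|dz_j/ds|\le dm_j/ds$. During one stage the mass of a receiver at most doubles. It therefore travels a distance at most $\log2$.

Take $D_*=\sqrt d\,D_1+2n+8$. Then $L\ge D_1$, and the receivers remain at least $D_1+8$ apart through all stages. By Lemma 4.1, while $|z_1-z_j|\in[4,7]$ this distance can decrease only through the motion of $z_j$. Thus
$$|z_1-z_j|\ge7-\log2>6.\tag{4.1}$$
The capacity $\kappa$ is bounded above and away from zero on configurations with distances at least $3$. Hence $m_1$ vanishes at a finite time $s_*$, at which the receivers have limits. Since receivers lose no mass, $a_1<a_2<\cdots$.

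**Remark 4.2.** Let $d\ge3$, and let all distances tend to infinity. The function $h$ is a constant $\bar h$ plus the Green potential of charges on the spheres, whose total variation $2\kappa$ stays bounded. The Green function of the torus is $O(|x|^{2-d})$, uniformly in $L$.

Near every receiver, $h$ therefore approaches the same function $\bar h\,(1-|y|^{2-d})$, and flux balance gives $\bar h\to1/n$. The evaporating swarm travels at most $\log(m_1(0)/m_1(s))$, so it remains far from the others until its mass is negligible. Each receiver thus gains $m_1/(n-1)+o(1)$, and distinct masses remain distinct.

### 4.2 Proof of Theorem 1.3

**Step 0: the initial layer.** At time zero $\mathcal D'=0$ and $\mathcal D\le C$. By Proposition 2.2, at time $\log^2\beta$ we have $\mathcal D=o(1)$, $M_i=\beta m_i+o(1)$ and $z_i=x_i+o(1)$.

It now suffices to treat one stage. We reset time to zero and assume that $\mathcal D_0=o(1)$ and that $(M(0)/\beta,z(0))$ converges to the masses and positions of $\pi^{k-1}$. The lightest swarm is labelled $1$.

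We take $M_0=\underline M$ in the definition of $\tau$, where $\underline M\to\infty$ slowly, as specified in Step 4. Proposition 2.2 gives $\sup_{t<\tau}\mathcal D_t=o(1)$. Theorem 1.2 can therefore be applied from any time before $\tau$, with a uniform $\eta=o(1)$.

**Step 1: the clock.** As long as $M_j-M_1\ge c\beta$ for all receivers, we have $u=p_*(h+o(1))$ in $C^1$. Put $E_t=\int_0^t\kappa(z)\,dA$, which is comparable to $A_t$. Then (1.6) gives
$$M_1(t)=M_1(0)-E_t+o(1+E_t),\qquad M_j(t)\ge M_j(0)-o(1+E_t).$$
Thus $A_t\le C\beta$, and the gap between the masses persists.

Since $(\log p)'=-1+o(1)$ on $[\underline M,\infty)$,
$$\dot E=\kappa(z)\,p(M_1(0))\,e^{E+o(1+E)}.$$
Separating variables, we obtain, uniformly for $t<\tau$,
$$p(M_1(0))\int_0^t\kappa(z)\,ds=1-e^{-E_t}+o(1).\tag{4.2}$$
In particular $\tau\le C/p(M_1(0))<e^{2\beta}$.

**Step 2: the macroscopic transfer.** Use $s=A_t/\beta$ as the time variable. By (1.6) and (1.7), the variables $M_i/\beta$ and $M_i(z_i-z_i(0))/\beta$ satisfy the integral form of (1.8) up to $o(1)$.

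In these variables the vector field of (1.8) is locally Lipschitz while $m_1>0$. By Gronwall's lemma and (4.1), $(M/\beta,z)$ converges to the solution of (1.8), uniformly on compact subsets of $[0,s_*)$.

**Step 3: the end of the evaporation.** Fix a small $\theta_0>0$, and restart at the first time $M_1=\theta_0\beta$. By the argument of Step 1, the clock $A$ then increases by at most $C\theta_0\beta$ before $\tau$.

By (1.6) and (1.7), the positions of the receivers and their masses $M_j/\beta$ change by at most $C\theta_0+o(1)$. They thus stay within $C\theta_0+o(1)$ of the positions $z_j'$ and the masses of $\pi^k$.

We must show that $z_1$ keeps away from the $z'_j$. Fix a small $\theta>0$. Divide time into successive intervals, on each of which $A$ increases by $\theta$ times the value of $M_1$ at the start of that interval. Apply Theorem 1.2 on each of them.

Over one interval, $M_1$ is multiplied by a factor in $[1-C\theta,1-c\theta]$. There are therefore $O(\log\beta)$ intervals. During one interval $z_1$ moves by at most $C\theta$, and its total displacement is
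$$\theta\,\mathcal R+O(\theta^2+\theta\theta_0)+o(1).$$
Here $\mathcal R$ is evaluated with $z_1$ at its starting point and the receivers at the $z'_j$.

By Lemma 4.1, if $\theta$ and $\theta_0$ are small, an interval starting with $|z_1-z'_j|\in[5,6]$ ends with a larger distance. By (4.1), the distance is initially larger than $6$. It therefore stays above $5$. Consequently $\tau$ is the time at which $M_1=\underline M$.

**Step 4: absorption of the remainder.** At time $\tau$, remove the index $1$ from (1.3). For the remaining family we have $\mathcal D\le K:=C\underline M$.

Choose $\underline M\to\infty$ so slowly that $C_K\le\log\beta$, and apply Proposition 2.2 with $M_0=\sqrt\beta$. After a further time $\log^2\beta$ we have $\mathcal D=o(1)$. Meanwhile the $M_j$ change by $O(\log^4\beta)$ and the $z_j$ by $o(1)$. Let $T_k$ be the corresponding original time.

Since $\theta_0$ was arbitrary, $\mu_{T_k}\to\pi^k$, and the hypotheses of the next stage hold.

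**Step 5: the lifetime.** While $E_t\le\sqrt\beta$, the configuration is $\pi^{k-1}$ up to $o(1)$, so $\kappa(z)=\kappa_k+o(1)$. By (4.2), this period has length
$$\frac{1+o(1)}{\kappa_k\,p(M_1(0))},$$
and the rest of the stage is negligible in comparison. The earlier stages are negligible too, because $a_{k-1}<a_k$.

Finally, $\mathcal D_0=o(1)$ implies that $M_1(0)=\beta\hat a_k+o(1)$; for $k=1$ this is Step 0. Multiplying the length above by $\beta$ gives (1.9), and the convergence on $[T_{k-1},(1-\delta)T_k]$ follows. ∎

### 4.3 Proof of Theorem 1.4

The function $H$ is continuous and non-decreasing. Choose $D'\in(D,3)$ with $H(D')<m_1$, and write $z_2-z_1=D_t\mathbf e_t$ with $|\mathbf e_t|=1$.

We work until $D_t$ leaves $(R,D')$, or $|M_i-\beta m_i|+|z_i-x_i|$ reaches $2$ for some $i$, or $t=e^{2\beta}$. Proposition 2.2 gives $\mathcal D\le C$ and $\mathcal D'=o(1)$ on this interval.

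**Step 1: upper bounds on the tails.** In Lemma 3.1 we have $\rho_0(G)=0$ and $G\le C\mathsf w$. Hence $\rho_t(G)\le Cp(\beta m_1)$. On $\{r\ge1-\delta\}$ we have $G\ge c\delta e^{\beta W(1-2\delta)}$. So, for each small $\eta>0$, there is $\delta>0$ such that, for large $\beta$,
$$\rho_t(r\ge1-\delta)\le e^{-\beta(m_1-2\eta)}.\tag{4.3}$$

Now consider
$$G_i=\chi_i\exp\big(\beta\min\{(m_i-\eta)\overline W(y_i),\ m_1-4\eta+\eta\overline W(y_i)\}\big).$$
On $\mathbb B_i$, both branches satisfy $\mathcal LG_i\le(C\beta-c\beta^2W'^2)G_i$, with $c$ depending on $\eta$. Thus $\mathcal LG_i\le-G_i$ for $C\beta^{-1/2}\le|y_i|\le1-\delta$.

For smaller $|y_i|$ we have $G_i\le C$. For larger $|y_i|$ we use (4.3) together with $G_i\le e^{\beta(m_1-3\eta)}$. It follows that $\rho(\mathcal LG_i)\le-\rho(G_i)+C\beta^2$, and so $\rho_t(G_i)\le C\beta^2$. Since $\eta$ is arbitrary,
$$\rho_t\big(\chi_i\mathbf 1_{|y_i|\ge a}\big)\le\exp\big(-\beta\,[\,(m_i\overline W(a))\wedge m_1-o(1)\,]\big).\tag{4.4}$$

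**Step 2: lower bounds on the tails.** In original time, the process $X^i-z_i$ has drift $-m_i\nabla W+O(1/\beta)$ inside the unit ball. The same is true for a member of the other population that lies in $\mathbb B_i$.

We use the Freidlin–Wentzell lower bound [8, Chapters 3–4]. The probability of staying in a fixed tube around a smooth path $\varphi$, from a starting point close enough to $\varphi(0)$, is at least
$$\exp\Big(-\frac\beta4\int|\dot\varphi+m_i\nabla W(\varphi)|^2-o(\beta)\Big).$$
The noise is additive, so by Gronwall's lemma the $O(1/\beta)$ drift does not affect this bound.

Every fixed neighbourhood of $z_i$ carries a fraction $m_i+o(1)$ of the mass. Follow the reversed gradient flow from a point near $0$ to a point $y$. For fixed $|y|<1$ and $\delta>0$, this gives
$$\rho_t\big(\mathbb B(z_i+y;\delta)\big)\ge e^{-\beta(m_i\overline W(y)+o(1))},\qquad t\ge1.\tag{4.5}$$

**Step 3: the force between the swarms.** Let
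$$\mathcal F=\iint\chi_1(x)\chi_2(x')\,\nabla W(x'-x)\,\rho(dx)\rho(dx').$$
The supports of $\chi_1$ and $\chi_2$ lie on opposite sides of the bisecting hyperplane. The integrand therefore has a non-negative component along $\mathbf e_t$.

Consider the sum of the two exponents in (4.4) on the set $\{|x-x'|\le1\}$. Its minimum is $H(D_t)<m_1$. Since $\overline W$ is strictly increasing on $[0,1]$, every minimizer satisfies
$$|x-z_1|+|x'-z_2|=D_t-1.$$
Such a pair lies on the segment $[z_1,z_2]$, with $x'-x=\mathbf e_t$.

Cover the set of pairs by finitely many small products of balls, and use (4.4) on each. For the lower bound, use (4.5) near a minimizer, with $|x-x'|$ slightly below $1$. Uniformly for $t\ge1$, we obtain
$$|\mathcal F|=e^{-\beta(H(D_t)+o(1))},\qquad\mathcal F=|\mathcal F|\,(\mathbf e_t+o(1)).\tag{4.6}$$

**Step 4: the motion.** Apply (1.4) to $\chi_i$ and to $\chi_ix$, in local coordinates. The force of $\chi_i\rho$ on itself vanishes by antisymmetry. Apart from $\pm\mathcal F$, every remaining term is $O(\beta\rho(r\ge1))$. By (4.3) and (4.6), this is $o(|\mathcal F|/\beta)$.

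Put $\bar z_i=\rho(\chi_ix)/(\beta m_i)$, which equals $z_i+o(1)$. For $t\ge1$,
$$\frac d{dt}(\bar z_2-\bar z_1)=-\frac{|\mathcal F|}{\beta m_1m_2}(\mathbf e_t+o(1)).$$
The derivatives of $m_1\bar z_1+m_2\bar z_2$ and of $\rho(\chi_i)$ are $o(|\mathcal F|/\beta)$. On $[0,1]$ all these quantities change by $o(1)$, because $\mathcal D'=o(1)$.

It follows that $\int|\mathcal F|\,dt\le C\beta$. The masses $M_i$, the barycentre and the direction $\mathbf e_t$ therefore change by $o(1)$.

Meanwhile $|\bar z_2-\bar z_1|$ decreases at speed $e^{-\beta(H(D_t)+o(1))}$. So the interval ends when $D_t=R$, after a time $e^{\beta(H(D)+o(1))}$. The position of the barycentre and the direction $\mathbf e$ then determine the limit of $\mu_{\mathcal C_R}$. ∎

## 5. On the first collision or evaporation in the particle system

We now prove Theorem 1.5. Initially $\mathcal D'=O(\beta/N)$. Steps 0 and 1 of Section 4.2 use only Proposition 2.2 and (1.6), in which $\mathcal N_i$ does not appear. They therefore hold w.h.p., and so does (4.2). It remains to account for the martingales in (1.7). They are mutually orthogonal and satisfy
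$$\langle\mathcal N_i\rangle_t=\frac{2\beta}N\int_0^t\rho_s(\mathbb B_i)\,ds\;I\le\frac{2\beta^2t}N\,I.\tag{5.1}$$

**Proof of (i).** Under either hypothesis, (4.2) shows that the stage lasts at most $C/p(M_1(0))=o(N)$. By (5.1) and Doob's inequality, $\sup_t|\mathcal N_i|=o(\beta)$ in probability. This suffices for Steps 2 and 5 of Section 4.2, and for the receivers in Step 3.

The phase treated in Step 3 lasts at most $C/p(\theta_0\beta)\le e^{\theta_0\beta}$, while $N\ge e^{\beta a_k/2}$. If $\theta_0<a_k/2$, the oscillation of $\mathcal N_1$ over this whole phase tends to zero in probability. The estimates on each of its intervals are thus unchanged.

We apply Proposition 2.2 and Theorem 1.2 at $O(\log\beta)$ stopping times, using the strong Markov property. The total probability of failure tends to zero. ∎

**Proof of (ii).** Define $S'\ge S$ like $S$, with $3$ in place of $R$. Before $S'$, Step 1 of Section 4.2 gives $A_t\le C\sqrt\beta$. Hence $M_i/\beta$ and $\rho(\mathbb B_i)/\beta$ both tend to $m_i$.

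Continue the $\mathcal N_i$ after $S'$ by independent Brownian motions with variance $2\beta^2m_i/N$ per unit time. By (5.1) and the martingale central limit theorem,
$$\big(\beta^{-1}\mathcal N_i(N\,\cdot)\big)_i\longrightarrow\big(\sqrt{2m_i}\,\mathcal B^i\big)_i$$
in law, locally uniformly. Use (1.7) and let $\eta\downarrow0$, which also removes the restriction on the displacement. On bounded intervals of $s$, with $Ns\le S'$, we obtain in probability
$$z_i(Ns)=x_i+\frac{\mathcal N_i(Ns)}{\beta m_i}+o(1).$$

By (4.2),
$$\Lambda\int_0^s\kappa(z(Ns'))\,ds'=1-e^{-E_{Ns}}+o(1).$$
The left-hand side is therefore at most $1+o(1)$ before $S'/N$. It equals $1+o(1)$ when $M_1$ reaches $\beta m_1-\sqrt\beta$, because then $E\to\infty$.

If $\Lambda=0$, this threshold is not reached on any bounded interval. If $\Lambda>0$, the integral grows at a rate bounded away from zero, which identifies the limit of the threshold time as $s_e$.

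Finally, $s_c$ is almost surely finite, and the distance between the two Brownian motions involved falls below $R$ immediately after $s_c$. So $s_c\wedge s_e$ is an almost surely continuous functional of $Z$. The continuous mapping theorem concludes the proof. ∎
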